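\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremintro}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Roth's theorem for $k$th powers in $(1+o(1))k\log k$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s\geq k(\log k+4.3)+6$ and let $\lambda_1,\dots,\lambda_s$ be non-zero integers with sum zero. We prove that for large $N$, every subset of $[N]$ of density $(\log N)^{-c_k}$ contains distinct integers with $\lambda_1y_1^k+\dots+\lambda_sy_s^k=0$. For general coefficients, about $k^2$ variables were previously needed even in sets of positive density. This solves a problem of Chow, Lindqvist and Prendiville.
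\end{abstract}

\maketitle

\section{Introduction}

Roth~\cite{Roth} proved that a linear equation in three or more variables, with coefficients summing to zero, has non-trivial solutions in every dense set of integers. We study how many variables are needed for the same to hold for
\begin{equation}\label{eq:main}
\lambda_1y_1^k+\dots+\lambda_sy_s^k=0,
\qquad \lambda_i\in\Z\smallsetminus\{0\},\quad \lambda_1+\dots+\lambda_s=0,
\end{equation}
where $k\geq2$. A solution is \emph{non-trivial} if the $y_i$ are distinct. The condition on the sum of the coefficients cannot be dropped, as one sees from the integers congruent to $1$ modulo a large prime.

One approach is to adjoin to \eqref{eq:main} the corresponding equations of degrees $1,\dots,k-1$, which makes the system translation-invariant. For squares this was done by Smith~\cite{Smith} and Keil~\cite{Keil}. Henriot~\cite{Hen} then reached sets of density $(\log N)^{-c}$ with seven variables, and later treated higher degrees~\cite{Hen2}. Whenever the enlarged system has one non-trivial solution, Szemer\'edi's theorem also applies, and quasipolynomial bounds for that theorem have recently been announced~\cite{OAI}. However, the enlarged system may have no such solution, however large $s$ is. This happens for $y_1^k+\dots+y_{s-1}^k=(s-1)y_s^k$, by convexity.

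General coefficients were first handled by Browning and Prendiville~\cite{BP}, for squares, using Green's transference principle~\cite{Green}. Chow~\cite{Chow} treated $k$th powers of primes in $k^2+1$ variables, and Chapman and Chow~\cite{CC} treated polynomial values. These works give the following, with bounds of iterated logarithmic type where bounds are stated.

\begin{theoremintro}[Browning--Prendiville, Chow, Chapman--Chow]\label{thm:old}
There exists $s_1(k)=(1+o(1))k^2$, with $s_1(2)=5$, such that for $s\geq s_1(k)$ every set of positive upper density contains a non-trivial solution to \eqref{eq:main}.
\end{theoremintro}

The threshold $k^2$ is that of Vinogradov's mean value theorem. In Waring's problem one does much better by using smooth numbers, and the current record is $G(k)\leq\lceil k(\log k+4.20032)\rceil$, due to Br\"udern and Wooley~\cite{BW}. Chow, Lindqvist and Prendiville~\cite{CLP} used smooth numbers to prove the colouring version of Theorem~\ref{thm:old} in $(1+o(1))k\log k$ variables. They single out as a challenging problem the task of going substantially below $k^2$ variables in the density version~\cite[\S1.2]{CLP}, the obstacle being that a dense set may contain no smooth numbers at all. We solve this problem, with a logarithmic density bound.

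\begin{theoremintro}\label{thm:main}
For every $k\geq2$ there exists $c=c(k)>0$ with the following property. Suppose that
\[
s\geq k(\log k+4.3)+6
\]
and that $N$ is large in terms of $k$ and $\lambda_1,\dots,\lambda_s$. Then every subset of $[N]$ of density at least $(\log N)^{-c}$ contains a non-trivial solution to \eqref{eq:main}.
\end{theoremintro}

The number of variables enters only through a mean value. We call positive integers $(t,u)$, with $t\geq k$, a \emph{mean value pair} if the equation $y_1^k+\dots+y_t^k=y_{t+1}^k+\dots+y_{2t}^k$ has at most $X^{2t-k+o(1)}$ solutions in $X^{1/u}$-smooth integers $y_i\in[X]$.

\begin{theoremintro}\label{thm:general}
If $(t,u)$ is a mean value pair, then the conclusion of Theorem~\ref{thm:main} holds for every $s>2t$, with $c$ depending only on $k$ and $u$.
\end{theoremintro}

Our argument has two parts. The first shows that a dense set contains a dilate of a dense subset of a special set of smooth numbers, built so as to be distributed in progressions like the integers themselves. It rests on the independent model for prime factors and on the irregular spacing of those factors, both classical~\cite{HT}. Restricting to integers with a convenient typical factorization is also familiar from work of Matom\"aki and Radziwi\l\l~\cite{MR}.

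The second part is built on Henriot's version~\cite{Hen} of the energy increment of Heath-Brown~\cite{HB} and Szemer\'edi~\cite{Sz}. In that method the balanced function is smoothed at all large frequencies at once, and an $L^2$ restriction estimate takes the place of Plancherel's identity. Since \eqref{eq:main} is not translation-invariant, we run it on Bohr sets, following Bourgain~\cite{Bou99}. This calls for a restriction estimate which loses nothing when localized to a Bohr set (Proposition~\ref{prop:restr}). We also use the $W$-trick of~\cite{Green,BP}, the large values argument of Bourgain~\cite{Bou89}, and a quantitative form of the reduction to irrational frequencies of Green and Tao~\cite{GT}. The regularity method of~\cite{GT} has been applied to diagonal equations by Chow, Prendiville and Vazquez~\cite{CPV}.

\section{Notation}

We put $\T=\R/\Z$, write $\|\cdot\|$ for the distance to $\Z$, and let $e(x)=e^{2\pi ix}$. The Fourier transform of a function on $\Z$ is $\wh g(\xi)=\sum_mg(m)e(m\xi)$, and the \emph{spectrum} of $g$ is the support of $\wh g$. Norms are taken with respect to counting measure on $\Z$ and Haar measure on $\T$. An integer is $Y$-smooth if its prime factors are at most $Y$, and the \emph{$Y$-smooth part} of an integer is its largest $Y$-smooth divisor. The letter $p$ denotes a prime.

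Implied constants may depend on $k$, $s$, the $\lambda_i$ and the pair $(t,u)$. The positive exponents $c,c_0,c_1,\dots$ depend only on $k$ and $u$. The parameters $N$ and $X$ are always assumed large.

\section{Outline and organization of the paper}

Equation \eqref{eq:main} is homogeneous, so we may replace $A$ by $\{y:my\in A\}$ for any $m$. Almost every integer has, at some scale, a cluster of $2u$ prime factors of comparable logarithmic size which together dwarf all its smaller prime factors. It then factors as $xbm$, where $x$ is small, $b$ is the cluster, and $m$ has only larger prime factors. Fixing $m$ leaves a dense subset of a set $\cS$ of products $xb$. The elements of $\cS$ are smooth, so mean values are available in $k\log k$ variables. The variable $x$ runs over \emph{all} integers in an interval, so exponential sums over $\cS$ can be evaluated with a power saving. This reduction is made in Section~\ref{sec:red}.

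Inside $\cS$ we increase the density of $A$ on \emph{cells}, which are defined by a congruence condition and a Bohr condition on $y^k$. If a cell contains no non-trivial solution, then the balanced function $g$ of $A$ has large Fourier energy on a set $E$ made of $R$ pieces, where $R$ is bounded by a power of the inverse density. We choose a measure $\mu$, carried by a finer Bohr set, with $|\wh\mu|\geq\frac12$ on $E$. If $\nu$ denotes the natural weight on the $k$th powers in the cell, our restriction estimate gives
\[
\int_E|\wh g|^2\leq4\int_E|\wh{g*\mu}|^2\ll R\sum_m\frac{|g*\mu(m)|^2}{\nu*\mu(m)}.
\]
The last sum is essentially the variance of the density of $A$ over finer cells, so one of those cells carries a density increment.

The iteration is performed in Section~\ref{sec:iter}, assuming the increment. Sections~\ref{sec:prep} and~\ref{sec:restr} supply the exponential sum and restriction estimates. The energy is located in Section~\ref{sec:energy} and turned into an increment in Section~\ref{sec:smooth}.

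\section{Reduction to a set of smooth numbers}\label{sec:red}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general} and the next statement, which is a routine consequence of known results.

\begin{proposition}\label{prop:mv}
For every $k\geq2$ there is a mean value pair with $2t\leq k(\log k+4.3)+5$.
\end{proposition}

\begin{proof}
For $k\leq3$, Hua's lemma~\cite[Lemma~2.5]{Vau} allows $2t=2^k$ and $u=1$. Let $k\geq4$. Write $F(\xi)=\sum_{y\leq X}e(\xi y^k)$, and let $f(\xi)$ be the same sum restricted to $X^{1/u}$-smooth $y$. Let $\mathfrak M$ be the set of $\xi$ with $\|q\xi\|\leq X^{1/2-k}$ for some $q\leq X^{1/2}$, and let $\mathfrak m$ be its complement. An exponent $\Delta_r$ is \emph{admissible} if for each $\eps>0$ we have $\int|f|^r\ll X^{r-k+\Delta_r+\eps}$ once $u$ is large enough. We quote two results.
\begin{itemize}
\item For even $r\geq4$, the positive root of $\Delta_re^{\Delta_r/k}=ke^{1-r/k}$ is admissible (Wooley~\cite[Theorem~2.1]{Woo}).
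\item If $\Delta_r$ and $\Delta_{2k}$ are admissible, and $r'$ is a positive integer with $\Delta_r<r'(k-2\Delta_{2k})/4k^2$, then $\int_{\mathfrak m}|f|^{r+r'}\ll X^{r+r'-k}$ for some fixed $u$ (a special case of~\cite[Theorems~5.2 and~5.3]{BW}).
\end{itemize}
The first gives $\Delta_{2k}\leq0.28k$. Let $r$ be the least even integer with $r\geq k(\log k+3.3)$, so that $\Delta_r\leq e^{-2.3}<0.11$. The second result then applies with $r'$ the even element of $\{k,k+1\}$.

Put $2t=r+r'+2$ and $I=\int|f|^{2t}$. The standard major arc bounds~\cite[Chapter~4]{Vau} give $\int_{\mathfrak M}|F|^{2t}\ll X^{2t-k}$, as $t>k$. By counting solutions and by H\"older's inequality,
\[
I\leq\int|F|^2|f|^{2t-2}\ll X^{2t-k}+X^{(2t-k)/t}I^{1-1/t}.
\]
Hence $I\ll X^{2t-k}$.
\end{proof}

From now on we fix a mean value pair $(t,u)$ and assume $s>2t$, so that $s\geq2k+1$. Suppose that
\[
Y^{24u}\leq X\leq Y^{58u},\qquad Y/2\leq X/P\leq2Y^{10}.
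\]
Let $\cP\subset(P,2P]$ be a set of integers with all their prime factors in $(Y^{12},Y^{24}]$, and such that $\varpi:=\sum_{b\in\cP}1/b\geq(\log X)^{-12}$. We call
\[
\cS=\{xb:\ x\in\Z,\ b\in\cP,\ X<xb\leq2X\}
\]
a \emph{factored set of size $X$}. Here $x\leq4Y^{10}$ is the $Y^{12}$-smooth part of $xb$, so the representation is unique and $|\cS|=(1+o(1))\varpi X$. Every element of $\cS$ is $X^{1/u}$-smooth.

\begin{proposition}[Passing to a dilate]\label{prop:dilate}
There exists $c_1>0$ such that the following holds. If $A\subset[N]$ has density $\delta_0\geq(\log N)^{-c_1}$, then there are an integer $m\geq1$ and a factored set $\cS$ of size $X\geq\exp((\log N)^{1/4})$ such that
\[
|\{y\in\cS:my\in A\}|\geq\frac{\delta_0}{\log\log N}|\cS|.
\]
\end{proposition}

\begin{proof}
Let $Y_0=\exp((\log N)^{1/4})$ and $Y_{j+1}=Y_j^{24}$. Let $J$ be maximal with $Y_J\leq\exp((\log N)^{1/2})$, so that $J=\lfloor\log\log N/(4\log24)\rfloor$. An index $0\leq j<J$ is \emph{good} for an integer $n$ if, with $Y=Y_j$,
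\begin{enumerate}
\item[(a)] the $Y$-smooth part of $n$ is at most $Y^8$;
\item[(b)] the part of $n$ composed of primes in $(Y,Y^{24}]$ is a product of one prime in $(Y,Y^2]$ and $2u$ distinct primes in $(Y^{12},Y^{24}]$.
\end{enumerate}

Consider first a random $Y_J$-smooth integer, taking the value $d$ with probability $d^{-1}\prod_{p\leq Y_J}(1-1/p)$. Its exponents at distinct primes are independent. By Mertens' estimates, (b) holds with probability at least some $\beta=\beta(u)\in(0,1)$. Let $Y_j^{S_j}$ be its $Y_j$-smooth part. Then $S_{j+1}=S_j/24+\zeta_j$, where $\zeta_j$ depends only on the primes in $(Y_j,Y_{j+1}]$. We have $\E\zeta_j\leq2$ and $\E S_0\leq2$.

Put $V_j=1+\beta S_j/4$ if no index below $j$ is good, and $V_j=0$ otherwise. Condition on the exponents of the primes up to $Y_j$, and suppose that $V_j\neq0$. If $S_j\leq8$, the conditional mean of $V_{j+1}$ is at most
\[
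1-\beta+\tfrac\beta4\big(\tfrac{S_j}{24}+2\big)\leq(1-\beta/2)V_j.
\]
If $S_j>8$, it is at most $1+\beta S_j/8\leq(1-\beta/3)V_j$. Therefore the probability that no index is good is at most $\E V_J\leq2(1-\beta/3)^J\ll(\log N)^{-c}$.

We transfer this to $[N]$. For $d\leq N^{1/2}$, the upper bound sieve shows that $O(Nd^{-1}\prod_{p\leq Y_J}(1-1/p))$ integers in $[N]$ have $Y_J$-smooth part $d$. The logarithm of the $Y_J$-smooth part has mean $O(\log Y_J)$ on $[N]$, so this part exceeds $N^{1/2}$ for $O(N(\log N)^{-1/2})$ integers. Thus all but $O(N(\log N)^{-c})$ integers in $[N]$ have a good index.

For $P$ a power of two, let $\cP_{j,P}$ be the set of products in $(P,2P]$ of $2u$ distinct primes from $(Y_j^{12},Y_j^{24}]$. Call this set \emph{thin} if its reciprocal sum is below $(\log N)^{-3}$. Only $O(N/\log N)$ integers in $[N]$ have a divisor in a thin set. So if $c_1$ is small, there is an index $j$ which is good for at least $\delta_0N/2J$ elements of $A$ having no such divisor.

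Let $Y=Y_j$. Each of these elements equals $xbm$, where $Y<x\leq Y^{10}$, $b$ lies in a set $\cP_{j,P}$ which is not thin, and $m$ has no prime factor up to $Y^{24}$. If $X$ is the power of two with $X<xb\leq2X$, then $X,Y,P$ and $\cP_{j,P}$ define a factored set $\cS$, and our element lies in $m\cS\subset[2N]$. Any element of $m\cS$ determines its three factors, and hence determines $(P,X,m)$. The sets $m\cS$ so obtained are therefore disjoint, and $A$ has density at least $\delta_0/4J$ in one of them.
\end{proof}

\begin{proposition}\label{prop:factored}
Let $\cS$ be a factored set of size $X$. Every $A\subset\cS$ with $|A|\geq(\log X)^{-1/(5760k^3)}|\cS|$ contains a non-trivial solution to \eqref{eq:main}.
\end{proposition}

Since \eqref{eq:main} is homogeneous, these two propositions imply Theorem~\ref{thm:general} with $c=\min(c_1,1/(24000k^3))$. It remains to prove Proposition~\ref{prop:factored}.

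\section{The iteration}\label{sec:iter}

Fix a factored set $\cS$ of size $X$, and a set $A\subset\cS$ with no non-trivial solution to \eqref{eq:main}. Define $\delta$ by $\log X=\delta^{-2880k^3}$, and put
\begin{gather*}
\eps=\delta^{30k^2},\qquad\gamma=\eps^2,\qquad z=\gamma^{-k},\qquad\ell=z^4,\qquad\tau=\ell^{-2},\\
M=e^\ell,\qquad K=\lceil e^{\ell^2}\rceil,\qquad H=e^{\ell^4},\qquad W=k^2\prod_{p\leq z}p.
\end{gather*}
Thus $X=\exp(\ell^{12})$, and any fixed power of $M$ is $K^{o(1)}$. Define $\nu^*(y^k)=ky^{k-1}/\varpi$ for $y\in\cS$, and let $\nu^*$ vanish at all other integers.

A \emph{box} is a triple $B=(\theta,\rho,L)$ with $\theta\in\R^d$, $d\geq0$ and $\rho,L>0$. We write $\tau B=(\theta,\tau\rho,\tau L)$, and for $m\in\Z$ we set
\begin{gather*}
|m|_B=\max\Big(\frac{|m|}L,\frac{\|\theta_1m\|}\rho,\dots,\frac{\|\theta_dm\|}\rho\Big),\\
v_B(m)=\max\big(e^{-\ell|m|_B}-e^{-\ell},0\big),\qquad w_B=v_B^2,\qquad Z_B=\sum_mw_B(m).
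\end{gather*}
We call $\theta$ \emph{irrational} if $\|\bfb\cdot\theta-a/q\|>1/X$ for every $\bfb\in\Z^d$ with $|\bfb|_\infty\leq H$ and every reduced fraction with $2\leq q\leq H$. A pair of integers $(n,D)$, with $D\neq0$, is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $n$ is congruent to a $k$th power modulo $D$;
\item[(A2)] $W$ divides $D/\gcd(n,D)$;
\item[(A3)] $k$ divides $\ord_pD$ for every $p>z$.
\end{enumerate}

For $0\leq j\leq2/\eps$, a \emph{cell of depth $j$} is a triple $\cC=(n,D,B)$, where $(n,D)$ is admissible, $B=(\theta,\rho,L)$ is a box with $\theta$ irrational, and
\begin{gather*}
d\leq j/\eps,\qquad\tau^{3j}\leq\rho\leq1,\qquad|D|\leq e^{(j+1)\ell^9},\qquad L\geq X^ke^{-(j+1)\ell^9},\\
[n-4|D|L,\ n+4|D|L]\subset(X^k,(2X)^k].
\end{gather*}
In particular, every cell satisfies
\begin{equation}\label{eq:sizes}
d\leq\ell^{1/4},\qquad\log(1/\rho)\leq\ell^{1/4},\qquad|D|=X^{o(1)},\qquad L=X^{k-o(1)}.
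\end{equation}
Let $\sigma(n,D)\geq1$ be the number of $k$th roots of $n$ modulo $D$. The \emph{majorant} of the cell is
\[
\nu(m)=\nu^*(n+Dm)/\sigma(n,D).
\]
Let $\chi(m)=1$ if $n+Dm$ is the $k$th power of an element of $A$, and $\chi(m)=0$ otherwise. The \emph{density} of the cell is $\sum\chi\nu w_B/\sum\nu w_B$; the denominator is positive by \eqref{eq:equi} below.

\begin{proposition}[Density increment]\label{prop:incr}
If a cell of depth $j\leq1/\eps$ has density $\alpha\geq2\delta$, then some cell of depth $j+1$ has density at least $\alpha+\eps$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:factored}]
Suppose that $|A|\geq\delta^{1/2}|\cS|$. Put $h=\lceil\log_2(1/\delta)\rceil$ and $D=W^{kh}$, and let $B$ be the box with $d=0$, $\rho=1$ and $L=\delta X^k/D$. Remove from $A$ those $y$ which are divisible by $p^h$ for some $p\leq z$, and those for which $y^k$ is within $5\delta X^k$ of $X^k$ or $(2X)^k$. Counting the factor $x$ for each $b\in\cP$ shows that $O(\delta|\cS|)$ elements are removed. The remaining ones therefore carry a proportion $\gg\delta^{1/2}$ of the mass of $\nu^*$.

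For any remaining $y$ and any $|m|\leq L$, the triple $(y^k-Dm,D,B)$ is a cell of depth $0$. Summing $\sum_m\nu^*(n+Dm)w_B(m)$ over all cells $(n,D,B)$, with and without the factor $\chi$, we find one of density $\gg\delta^{1/2}$, and so at least $2\delta$. After $\lfloor1/\eps\rfloor+1$ applications of Proposition~\ref{prop:incr} the density exceeds $1$, a contradiction.
\end{proof}

\section{Exponential sums and Bohr weights}\label{sec:prep}

In this section and the next, $(n,D,B)$ is a cell with majorant $\nu$, and we drop the subscript $B$ from $v$, $w$ and $Z$. We use the trapezoid
\[
T(m)=\int_2^31_{|m|\leq xL}\,dx,
\]
which equals $1$ on $[-2L,2L]$. For a reduced fraction $a/q$, let $S(a/q)$ be the mean of $e(a(y^k-n)/Dq)$ over the residues $y$ modulo $Dq$ with $y^k\equiv n\pmod D$.

\begin{lemma}\label{lem:local}
We have $S(a/q)\ll q^{-1/k}$, and $S(a/q)=0$ for $1<q\leq z$. If $D'$ is a non-zero integer with no prime factor above $z$, then for every $m$ the pair $(n+Dm,DD')$ is admissible and $\sigma(n+Dm,DD')=\sigma(n,D)$.
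\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may work one prime at a time. Let $y$ be Haar distributed in the $p$-adic integers $\Z_p$, conditioned on $y^k\equiv n\pmod{D\Z_p}$.

Suppose that $\ord_pD>\ord_pn+2\ord_pk$, which by (A2) includes all $p\leq z$. Then $\ord_py$ is determined. The $k$th power map sends Haar measure on $\Z_p^\times$ to Haar measure on a subgroup, which contains $1+pk^2\Z_p$ by Hensel's lemma. Hence $(y^k-n)/D$ is uniformly distributed in $\Z_p$. This gives the last assertion, and shows that $S(a/q)=0$ when $p\mid q$.

For any other prime we have $p>z$ and $\ord_pn\geq\ord_pD=kh$ for some integer $h$. Then $y=p^hy'$ with $y'$ uniform in $\Z_p$, and $(y^k-n)/D$ is a unit multiple of $y'^k$ plus a constant. If $q$ is composed of such primes, then $|S(a/q)|=q^{-1}|\sum_{y\bmod q}e(a'y^k/q)|$ for some $a'$ coprime to $q$. This is $O(q^{-1/k})$ by~\cite[Theorem~4.2]{Vau}.
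\end{proof}

\begin{lemma}\label{lem:weyl}
There exists $c_0>0$ such that for each $\xi\in\T$ there is a reduced fraction $a/q$ with $q>z$ and
\[
\sum_m(\nu(m)-1)T(m)e(m\xi)\ll\frac{Lq^{-1/k}}{(1+L\|\xi-a/q\|)^2}+LX^{-c_0}.
\]
In particular $\sum\nu T\ll L$.
\end{lemma}

\begin{proof}
Put $Q_0=Y^{1/10}$, which lies between two fixed positive powers of $X$. Let $I=[-xL,xL]$ with $2\leq x\leq3$. Every $O(X^{k-c})$ below is $O(LX^{-c_0})$ by \eqref{eq:sizes}.

\emph{Major arcs.} Suppose that $\xi=a/q+\beta$, where $a/q$ is reduced, $q\leq Q_0$ and $|\beta|\leq|D|Q_0X^{-k}$. Let $\phi$ be a $1$-bounded function of period $|D|q$, with mean $\bar\phi$. Each $b\in\cP$ is coprime to $Dq$, and $|\cP|\ll\varpi X/Y$. Summing over the multiples of each $b$ gives, for $X\leq X'\leq2X$,
\[
\frac1\varpi\sum_{y\in\cS,\ y\leq X'}\phi(y)=(X'-X)\bar\phi+O(|D|qX/Y).
\]
Take $\phi(y)=1_{y^k\equiv n\ (D)}\,e(a(y^k-n)/Dq)$, for which $\bar\phi=\sigma(n,D)S(a/q)/|D|$. By partial summation,
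\[
\sum_{m\in I}\nu(m)e(m\xi)=S(a/q)\int_Ie(\beta r)\,dr+O(|D|Q_0^2X^k/Y).
\]
Also $\sum_{m\in I}e(m\xi)=1_{q=1}\int_Ie(\beta r)\,dr+O(Q_0)$. We subtract, average over $x$, and apply Lemma~\ref{lem:local}. The claim follows, since the trapezoid has Fourier transform $O(L(1+L|\beta|)^{-2})$ on $\R$.

\emph{Minor arcs.} For all other $\xi$ we have $\sum_{m\in I}e(m\xi)\ll X^k/Q_0$. Detect the condition $y^k\equiv n\pmod D$ by additive characters. By partial summation and the bound $1/\varpi=X^{o(1)}$, it suffices to prove that
\[
\Sigma=\sum_{b\in\cP}\ \sum_{X<xb\leq X'}e(\xi'b^kx^k)\ll X^{1-c}
\]
whenever $D\xi'\equiv\xi\pmod1$ and $X'\leq2X$. For such $\xi'$, Dirichlet's theorem gives a reduced fraction with $|\xi'-a/q|\leq Q_0/(qX^k)$ and $q\leq X^k/Q_0$. Here $q>Q_0$, since $\xi$ is not on a major arc.

Apply Cauchy--Schwarz in $b$, extending $b$ to all of $(P,2P]$. This yields a sum of $e(\xi'b^k(x^k-x'^k))$ over a region meeting every line parallel to an axis in an interval. That property survives intersection with translates, so we may apply Weyl differencing $k$ times in $x$ and then $k-1$ times in $b$. Summing finally over $b$, we obtain
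\[
\Big(\frac{|\Sigma|}X\Big)^{4^k}\ll\E_{h_1,\dots,h_{2k-1}}\min\Big(1,\frac1{P\|k!^2\xi'h_1\cdots h_{2k-1}\|}\Big),
\]
where $|h_i|\leq2X/P$ for $i\leq k$ and $|h_i|\leq P$ for $i>k$. By the divisor bound and~\cite[Lemma~2.2]{Vau}, the right-hand side is at most
\[
X^{o(1)}\big(P/X+1/P+1/q+q/X^k\big)\leq X^{o(1)}/Q_0.\qedhere
\]
\end{proof}

For $K'\geq1$ we put
\[
U_B(K')=\{\bfb\cdot\theta+\beta:\ \bfb\in\Z^d,\ |\bfb|_\infty\leq K',\ |\beta|\leq K'/L\}\subset\T.
\]

\begin{lemma}\label{lem:weights}
We have $Z\geq L/M$. If $|r|_B\ll\tau$, then for all $m$,
\begin{equation}\label{eq:reg}
\begin{split}
|v(m+r)-v(m)|&\ll\ell^{-1}\big(v(m)+M^{-1}T(m)\big),\\
|w(m+r)-w(m)|&\ll\ell^{-1}\big(w(m)+M^{-2}T(m)\big).
\end{split}
\end{equation}
Moreover, there is a function $\psi:\Z\to[0,1]$ with spectrum in $U_B(K)$ such that
\begin{equation}\label{eq:approx}
|v(m)-\psi(m)|\leq K^{-1/4}(1+|m|/L)^{-2}.
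\end{equation}
\end{lemma}

\begin{proof}
By the pigeonhole principle, at least $(L/\ell)\lceil\ell/\rho\rceil^{-d}$ integers satisfy $|m|_B\leq1/\ell$, and $v(m)\geq1/3$ for each of them. With \eqref{eq:sizes} this gives the bound on $Z$.

By the triangle inequality for $|\cdot|_B$, we have
\[
|v(m+r)-v(m)|\ll\ell|r|_Be^{-\ell|m|_B}\ll\ell^{-1}(v(m)+M^{-1}),
\]
and the left-hand side vanishes for $|m|>2L$. This gives the first bound in \eqref{eq:reg}, and the second follows from it.

Finally, $v(m)=V(m/L,\theta m)$ for an $M$-Lipschitz function $V:\R\times\T^d\to[0,1]$ supported on $[-1,1]\times\T^d$. Convolve $V$ with the Fej\'er kernel of order $K$ in each variable, and evaluate at $(m/L,\theta m)$ to define $\psi$. The error is $O((d+1)MK^{-1/2})$ everywhere, and $\psi(m)\ll K^{-1}(L/m)^2$ for $|m|\geq2L$.
\end{proof}

The last preparatory lemma makes any frequency vector irrational at a moderate cost.

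\begin{lemma}\label{lem:irr}
If $\theta\in\R^d$ with $d\leq\ell^{1/4}$, then $G\theta$ is irrational for some positive $k$th power $G\leq\exp(\ell^{35/4})$.
\end{lemma}

\begin{proof}
Put $G_0=1$. If $G_i\theta$ fails to be irrational, as witnessed by $\bfb_i$ and $a/q$, put $G_{i+1}=q^kG_i$. Then $\|\bfb_i\cdot G_j\theta\|\leq G_j/X$ for all $j>i$.

Let $J=\lceil\ell^{9/2}\rceil$, so that $H^{kJ}\leq\exp(\ell^{35/4})$. Suppose that the process produces $\bfb_0,\dots,\bfb_{J-1}$. Since $2^J>(2JH+1)^d$, two subsets of these vectors have the same sum. Thus some $\bfb_i$ is a combination of earlier vectors with coefficients $0,\pm1$, and so $\|\bfb_i\cdot G_i\theta\|\leq JH^{kJ}/X$. But $\|\bfb_i\cdot G_i\theta\|\geq1/H-1/X$ by the choice of $\bfb_i$, which is a contradiction.
\end{proof}

\section{Restriction estimates}\label{sec:restr}

Put $\kappa=1-1/(k+\frac14)$. The point of the next estimate is that its constant does not depend on the dimension or the radius of the box. The use of high powers to separate rational frequencies is in the spirit of Ionescu and Wainger~\cite{IW}.

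\begin{proposition}\label{prop:restr}
There exists $c_2>0$ such that the following holds. Let $E\subset\T$ be a measurable set covered by $R\geq1$ translates of $U$, where either
\begin{enumerate}
\item[(i)] $U=U_B(K^2)$ and $R\leq K$, or
\item[(ii)] $U=[-1/L,1/L]$ and $R\leq X^{c_2}$.
\end{enumerate}
Then for all $h_1,h_2\in\ell^2(\Z)$ with spectrum in $E$,
\[
\Big|\sum_m(\nu-1)Th_1\overline{h_2}\Big|\ll\min(R^\kappa,\gamma R)\,\|h_1\|_2\|h_2\|_2.
\]
\end{proposition}

\begin{proof}
The measure of $U$ is at most $V/L$, where $V=(2K^2+1)^{d+1}$ in case (i) and $V=2$ in case (ii). Put $Q=z(RV)^k$ and $\iota=2k(4k+1)$. In case (i) we have $Q^{2\iota}\leq H$. In case (ii) we have $Q^{2\iota}\leq X^{1/2}$ if $c_2$ is small. In both cases we may assume $Q\leq X^{c_0}$. We claim that
\begin{equation}\label{eq:one}
\begin{gathered}
\text{each translate of $U+[-\iota Q/L,\iota Q/L]$ contains}\\
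\text{at most one rational of denominator at most $Q^\iota$.}
\end{gathered}
\end{equation}
Indeed, two such points of $\T$ would differ by a rational with denominator in $[2,Q^{2\iota}]$. In case (i) this contradicts the irrationality of $\theta$, and in case (ii) it contradicts $L\geq X^{3/2}$.

Let $\Psi(\beta)=L(1+L\|\beta\|)^{-2}1_{\|\beta\|\leq Q/L}$, so that $\int\Psi\leq2$. By Lemma~\ref{lem:weyl},
\begin{equation}\label{eq:kernel}
|\wh{(\nu-1)T}(\xi)|\ll LQ^{-1/k}+\sum_{z<q\leq Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}q^{-1/k}\Psi(\xi-a/q).
\end{equation}
By Fourier inversion, it suffices to bound the norm of the operator on $L^2(E)$ whose kernel at $(\xi,\xi')$ is the right-hand side evaluated at $\xi-\xi'$. The constant term contributes at most $Q^{-1/k}RV=\gamma$.

For fixed $\xi$, at most $R$ fractions $a/q$ contribute as $\xi'$ ranges over $E$, by \eqref{eq:one}. By Schur's test, the terms with $q>Q_1$ therefore define an operator of norm $O(RQ_1^{-1/k})$. Taking $Q_1=z$ gives the bound $\gamma R$. Taking $Q_1=R$ disposes of the terms with $q>R$ in the other bound.

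Let $\pi_q$ be the uniform probability measure on $q^{-1}\Z/\Z$, and let $\pi=\sum_{q\leq R}\pi_q$. The terms with $q\leq R$ in \eqref{eq:kernel} sum to at most $R^{1-1/k}\pi*\Psi$. Let $\mathcal A$ be the self-adjoint operator on $L^2(E)$ with kernel $\pi*\Psi(\xi-\xi')$. The kernel of $\mathcal A^\iota$ is non-negative and at most $\pi^{*\iota}*\Psi^{*\iota}(\xi-\xi')$. Since $\pi_q*\pi_{q'}=\pi_{\mathrm{lcm}(q,q')}$, the atoms of $\pi^{*\iota}$ have denominators at most $R^\iota$, and each has mass at most
\[
\sum_{q_1,\dots,q_\iota\leq R}\frac1{\mathrm{lcm}(q_1,\dots,q_\iota)}\ll R
\]
by the divisor bound. Schur's test and \eqref{eq:one} give $\|\mathcal A\|^\iota=\|\mathcal A^\iota\|\ll R^2$. As $1-1/k+2/\iota=\kappa$, the proof is complete.
\end{proof}

\begin{corollary}\label{cor:restr}
We have
\begin{equation}\label{eq:equi}
\sum\nu w=(1+O(\gamma))Z.
\end{equation}
Let $E$ be as in Proposition~\ref{prop:restr}, let $\mu$ be a finitely supported probability measure on $\Z$, and put $\wt\nu=(\nu T)*\mu$. If $h$ has spectrum in $E$, and $g$ vanishes wherever $\wt\nu$ does, then
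\begin{equation}\label{eq:L2}
\sum\wt\nu|h|^2\ll R^\kappa\|h\|_2^2,\qquad\int_E|\wh g|^2\ll R^\kappa\sum_{\wt\nu(m)>0}\frac{|g(m)|^2}{\wt\nu(m)}.
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{eq:equi}, take $R=1$ and $h_1=h_2=\psi$. By \eqref{eq:approx}, replacing $\psi^2$ by $w$ costs $O(K^{-1/4}L)$, which is $O(\gamma Z)$.

Translating $h$ does not change its spectrum, so the first bound in \eqref{eq:L2} follows by averaging Proposition~\ref{prop:restr} over $\mu$. For the second, define $h$ by $\wh h=1_E\wh g$ and apply Cauchy--Schwarz to $\int_E|\wh g|^2=\sum g\overline h$.
\end{proof}

\begin{proposition}\label{prop:Lp}
Let $s'=s-\frac14$. If $|g|\leq\nu1_{[-L,L]}$, then $\|\wh g\|_{s'}\ll L^{1-1/s'}$.
\end{proposition}

\begin{proof}
Suppose that $|\wh g|\geq\eta L$ at points $\zeta_1,\dots,\zeta_R$ which are $1/L$-separated, where $R\leq X^{c_2}$. Choose unimodular coefficients $\omega_i$ such that $\Theta(m)=\sum_i\omega_ie(\zeta_im)$ satisfies $\sum g\Theta\geq\eta LR$. Let
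\[
h(m)=\Theta(m)\frac{\sin(\pi m/2L)}{\pi m/2L}.
\]
Its spectrum consists of $R$ disjoint intervals of length $1/2L$. We have $\|h\|_2^2\ll RL$, and $|\Theta|\ll|h|$ on $[-L,L]$. By Cauchy--Schwarz and \eqref{eq:L2}, $(\eta LR)^2\ll L\cdot R^\kappa\cdot RL$, that is, $R\ll\eta^{-2k-1/2}$.

If $\eta\geq X^{-c_3}$ with $c_3$ small, this bound is $o(X^{c_2})$, so the assumption on $R$ may be dropped. Then $\{|\wh g|\geq\eta L\}$ has measure $O(\eta^{-2k-1/2}/L)$. Since $s'\geq2k+\frac34$, a dyadic summation shows that the set where $|\wh g|\geq X^{-c_3}L$ contributes $O(L^{s'-1})$ to $\int|\wh g|^{s'}$.

Next, $\nu\leq X^{k-1+o(1)}$ and the elements of $\cS$ are $X^{1/u}$-smooth. As $(t,u)$ is a mean value pair, it follows that $\int|\wh g|^{2t}\leq X^{k(2t-1)+o(1)}=L^{2t-1}X^{o(1)}$. Since $s'\geq2t+\frac34$, the remaining frequencies also contribute $O(L^{s'-1})$.
\end{proof}

For a large constant $C_0$, define
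\[
R(\eta)=\big\lceil C_0(\delta\eta^2)^{-k-1/4}\big\rceil,\qquad\Gamma_B(\eta)=\{\beta\in\T:|\wh w(\beta)|>Z/R(\eta)\}.
\]

\begin{proposition}[Covering the large spectrum]\label{prop:cover}
Suppose that the cell has density at least $\delta$. Let $F=\chi\nu w/\sum\chi\nu w$ and $M^{-9s}\leq\eta\leq1$. Then $\{|\wh F|\geq\eta\}$ is covered by $R(\eta)$ translates of $\Gamma_B(\eta)$, and $\Gamma_B(\eta)\subset U_B(2K)$.
\end{proposition}

\begin{proof}
Write $R=R(\eta)$, and note that $R\leq K^{1/20}$. The function $\psi^2$ has spectrum in $U_B(2K)$, and $\|w-\psi^2\|_1\ll K^{-1/4}L=o(Z/R)$. This proves the inclusion.

If the covering fails, a greedy choice gives $R$ points $\zeta_i$ with $|\wh F(\zeta_i)|\geq\eta$ whose pairwise differences lie outside $\Gamma_B(\eta)$. Form $\Theta$ as before, with $\sum F\Theta\geq\eta R$. Expanding the square gives $\sum w|\Theta|^2\leq2RZ$. Now apply \eqref{eq:L2} to $\psi\Theta$, using \eqref{eq:approx} twice:
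\[
\sum\nu w|\Theta|^2\ll R^\kappa\sum w|\Theta|^2+R^3K^{-1/4}L\ll R^{1+\kappa}Z.
\]
By \eqref{eq:equi}, we deduce that $\eta^2R^2\leq\sum F|\Theta|^2\ll\delta^{-1}R^{1+\kappa}$. This is false when $C_0$ is large.
\end{proof}

\section{From few solutions to restricted energy}\label{sec:energy}

We turn to Proposition~\ref{prop:incr}. Let $\cC_0=(n_0,D_0,B_0)$ be a cell of depth $j\leq1/\eps$ and density $\alpha\geq2\delta$. We assume for contradiction that
\begin{equation}\label{eq:noincr}
\text{every cell of depth $j+1$ has density at most $\alpha+\eps$.}
\end{equation}
Put $\Lambda=|\lambda_1\cdots\lambda_s|$ and $D_i=D_0\Lambda/\lambda_i$. Let $B_1=B_2=\tau B_0$, and let $B_i=\tau^2B_0$ for $i\geq3$. The first step is an averaging argument of the kind used by Bourgain~\cite{Bou99}.

\begin{lemma}\label{lem:centre}
There is an integer $n$ such that each $\cC_i=(n,D_i,B_i)$, for $1\leq i\leq s$, is a cell of depth $j+1$ and density $\alpha+O(\eps)$.
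\end{lemma}

\begin{proof}
Let $\nu_0,\chi_0,w_0,Z_0$ be attached to $\cC_0$, and let $m_0$ lie in the support of $w_0$. By Lemma~\ref{lem:local}, $(n_0+D_0m_0,D_i,B_i)$ is a cell of depth $j+1$ with majorant $m\mapsto\nu_0(m_0+\Lambda m/\lambda_i)$. By \eqref{eq:equi}, its density is
\[
\alpha_i(m_0)=\frac{1+O(\gamma)}{Z_{B_i}}\sum_m(\chi_0\nu_0)(m_0+\Lambda m/\lambda_i)\,w_{B_i}(m).
\]
All the shifts $r=\Lambda m/\lambda_i$ occurring here satisfy $|r|_{B_0}\ll\tau$. Choose $m_0$ at random with law $w_0/Z_0$. Then \eqref{eq:reg} and \eqref{eq:equi} give $\E\alpha_i(m_0)=\alpha+O(\gamma)$. The quantities $\alpha+\eps-\alpha_i(m_0)$ are non-negative by \eqref{eq:noincr}, and their sum over $i$ has mean at most $2s\eps$. Hence they are all at most $2s\eps$ for some $m_0$.
\end{proof}

Let $\nu_i,\chi_i$ be attached to $\cC_i$. From here on we write $B=(\theta,\rho,L)$ for $B_1$, and $v,w,Z,T,\psi$ refer to this box. We write $w',Z'$ for the objects attached to $B'=\tau B$. Define
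\[
f_i=\chi_i\nu_iv\quad(i=1,2),\qquad F_i=\frac{\chi_i\nu_iw'}{\sum\chi_i\nu_iw'}\quad(i\geq3),
\]
and let
\[
E(\eta)=\Big\{\xi\in\T:\max_{i\geq3}|\wh F_i(\xi)|\geq\eta\Big\}.
\]
For $M^{-9s}\leq\eta\leq1$, Proposition~\ref{prop:cover} covers $E(\eta)$ by $sR(\eta)$ translates of $\Gamma_{B'}(\eta)$, and this set lies in $U_{B'}(2K)\subset U_B(K^2)$. Put $\eta_0=\delta^{2k+6}$, $E=E(\eta_0)$ and $R_0=R(\eta_0)$. Our choice of $\eps$ ensures that
\begin{equation}\label{eq:R0}
\eps R_0^2\ll\delta^5.
\end{equation}

\begin{proposition}[Large restricted energy]\label{prop:energy}
The function $g=(\chi_1-\alpha)\nu_1v$ satisfies
\[
\int_E|\wh g|^2\gg\delta^4Z/R_0.
\]
\end{proposition}

\begin{proof}
Let $\Phi=\wh F_3\cdots\wh F_s$, and consider
\[
\mathcal N=\int\wh f_1\wh f_2\Phi=\sum_{m_1+\dots+m_s=0}f_1(m_1)f_2(m_2)F_3(m_3)\cdots F_s(m_s).
\]
In each non-zero term we have $n+D_im_i=y_i^k$ with $y_i\in A$, and
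\[
\sum\lambda_iy_i^k=n\sum\lambda_i+D_0\Lambda\sum m_i=0.
\]
So two of the $y_i$ coincide. Let $f(\xi)=\sum_{y\in\cS}e(\xi y^k)$, for which $\int|f|^s\leq X^{s-k+o(1)}$. By orthogonality and H\"older's inequality, the number of solutions in $\cS$ with two equal variables is
\[
\ll X\Big(\int|f|^s\Big)^{1-2/s}\leq X^{s-k-1/s+o(1)},
\]
because $s\geq2k+1$. Since $f_i\leq X^{k-1+o(1)}$ and $F_i\leq X^{-1+o(1)}$, we get $\mathcal N\leq X^{k-1/s+o(1)}=o(\delta^2Z)$.

On the other hand, $F_3*\dots*F_s$ is a probability measure supported on integers $r$ with $|r|_B\leq s\tau$. As $v$ is even, \eqref{eq:reg}, \eqref{eq:equi} and Lemma~\ref{lem:centre} give
\[
\int\wh v\,\wh f_2\Phi=\sum\chi_2\nu_2w+O(Z/\ell)=(\alpha+O(\eps))Z.
\]
Writing $f=f_1-\alpha v$ from now on, we conclude that
\begin{equation}\label{eq:disc}
\int|\wh f\,\wh f_2\Phi|\geq\delta^2Z.
\end{equation}

We next show that the frequencies outside $E$ contribute little. By \eqref{eq:L2}, \eqref{eq:equi} and Parseval's identity for $v$, we have
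\begin{equation}\label{eq:levels}
\int_{E(\eta)}\big(|\wh f|^2+|\wh f_2|^2\big)\ll R(\eta)^\kappa Z\ll(\delta\eta^2)^{-k+3/4}Z
\end{equation}
for $M^{-9s}\leq\eta\leq1$. Outside $E(2\eta)$ we have $|\Phi|\ll\eta^{2k-1}$. Hence $E(\eta)\smallsetminus E(2\eta)$ contributes $O(\delta^{-k}\eta^{1/2}Z)$ to \eqref{eq:disc}. Sum this over $\eta=\eta_0/2,\eta_0/4,\dots$, stopping at the first value $\eta_*\leq M^{-8s}$. The total is $O(\delta^3Z)$.

Outside $E(\eta_*)$ we use $|\wh F_3|\leq M^{-2s}|\wh F_3|^{3/4}$ and H\"older's inequality with exponent $s'$. Proposition~\ref{prop:Lp} gives
\[
\|\wh f\|_{s'}+\|\wh f_2\|_{s'}\ll L^{1-1/s'},\qquad\|\wh F_i\|_{s'}\ll M^2L^{-1/s'}.
\]
Here $v$ is handled by Parseval's identity and the trivial bound, and we used $Z'\geq\tau L/M$. These frequencies therefore contribute $O(M^{-2s}M^{2(s'-2)}L)=O(Z/M)$.

At least half of the lower bound \eqref{eq:disc} thus comes from $E$. Since $|\Phi|\leq1$, Cauchy--Schwarz and \eqref{eq:levels} yield
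\[
\int_E|\wh f|^2\gg\delta^4Z/R_0.
\]
Finally, $f=g+\alpha(\nu_1-1)v$. Let $h$ have spectrum in $E$, with $\|h\|_2=1$. Apply Proposition~\ref{prop:restr} to $\psi$ and $h$, on the set $E\cup U_B(K)$. With \eqref{eq:approx} and \eqref{eq:L2}, this gives
\[
\Big|\sum(\nu_1-1)v\overline h\Big|\ll\gamma R_0\|\psi\|_2+K^{-1/4}\sum(\nu_1+1)T|h|\ll\gamma R_0Z^{1/2}.
\]
By duality, $(\nu_1-1)v$ has energy $O(\gamma^2R_0^2Z)$ on $E$. This is $o(\delta^4Z/R_0)$ by \eqref{eq:R0}, and the proposition follows.
\end{proof}

\section{Smoothing and the density increment}\label{sec:smooth}

Let $\zeta_1,\dots,\zeta_R$, with $R\leq sR_0\leq1/\eps$, be real numbers such that the sets $\zeta_i+\Gamma_{B'}(\eta_0)$ cover $E$. Apply Lemma~\ref{lem:irr} to $\theta^\sharp=(\theta,\zeta_1,\dots,\zeta_R)$ to obtain a $k$th power $G$, and put
\[
B^\sharp=(G\theta^\sharp,\ \tau^2\rho,\ \tau^2L/G).
\]
Let $\mu$ be the image of the probability measure $w_{B^\sharp}/Z_{B^\sharp}$ under $m\mapsto Gm$. It is symmetric, and every $r$ in its support satisfies
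\begin{equation}\label{eq:small}
|r|_B\leq\tau^2,\qquad|r|_{B'}\leq\tau,\qquad\|\zeta_ir\|\leq\tau^2.
\end{equation}
Define $\wt\nu=(\nu_1T)*\mu$. Where $\wt\nu>0$, define $\wt\chi=((\chi_1\nu_1T)*\mu)/\wt\nu$.

\begin{proposition}[Large variance]\label{prop:var}
We have $\sum w(\wt\chi-\alpha)^2\wt\nu\gg\delta^4Z/R_0^2$.
\end{proposition}

\begin{proof}
Let $\beta\in\Gamma_{B'}(\eta_0)$, and let $r$ lie in the support of $\mu$. By \eqref{eq:reg} applied to $B'$,
\[
|1-e(\beta r)|\,\frac{Z'}{R_0}\leq\sum_m|w'(m+r)-w'(m)|\ll\frac{Z'}\ell.
\]
Together with \eqref{eq:small}, this shows that $|\wh\mu|\geq\frac12$ on $E$. Proposition~\ref{prop:energy} and the restriction estimate \eqref{eq:L2} now give
\[
\frac{\delta^4Z}{R_0}\ll\int_E|\wh{g*\mu}|^2\ll R_0\sum_{\wt\nu(m)>0}\frac{|g*\mu(m)|^2}{\wt\nu(m)}.
\]
By \eqref{eq:reg},
\[
g*\mu=v(\wt\chi-\alpha)\wt\nu+O\big(\ell^{-1}(v+M^{-1})\wt\nu\big).
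\]
We also have $\sum\wt\nu\ll L$ and $\sum w\wt\nu\ll Z$, the latter by \eqref{eq:reg} and \eqref{eq:equi}. So the error term contributes $O(Z/\ell^2)$ to the last sum, which is negligible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:incr}]
Suppose that $w(m)\wt\nu(m)>0$. We check that $(n+D_1m,D_1G,B^\sharp)$ is a cell of depth $j+1$. Condition (A1) holds because $\wt\nu(m)>0$. Condition (A2) holds because $\ord_p(n+D_1m)=\ord_pn$ for $p\leq z$. Condition (A3) holds because $G$ is a $k$th power. Compared with $\cC_0$, the dimension has grown by at most $1/\eps$ and the radius has been multiplied by $\tau^3$. The modulus and the length have changed by factors of at most $e^{\ell^9}$. The interval of the new cell lies within that of $\cC_1$.

This cell has density $\wt\chi(m)$, so $\wt\chi(m)\leq\alpha+\eps$ by \eqref{eq:noincr}. Consequently
\[
(\wt\chi(m)-\alpha)^2\leq|\wt\chi(m)-\alpha|\leq\alpha+2\eps-\wt\chi(m).
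\]
By \eqref{eq:reg}, \eqref{eq:equi} and Lemma~\ref{lem:centre},
\[
\sum w\wt\nu=(1+O(\gamma))Z,\qquad\sum w\wt\chi\wt\nu=\sum\chi_1\nu_1w+O(Z/\ell)=(\alpha+O(\eps))Z.
\]
Hence $\sum w(\wt\chi-\alpha)^2\wt\nu\ll\eps Z$. By \eqref{eq:R0}, this contradicts Proposition~\ref{prop:var}. So \eqref{eq:noincr} is false.
\end{proof}

This proves Proposition~\ref{prop:factored}, and with it Theorems~\ref{thm:main} and~\ref{thm:general}.

\section{Final remarks}

In~\cite{Hen} the large frequencies are selected so that the increment grows with their number. This pays for the passage to a progression of length $N^{c/R^3}$. We use the smoothing and restriction steps of that argument, but not this selection, because on Bohr sets an increment which is a power of $\delta$ is affordable. One consequence is that our exponent $c$ does not depend on the coefficients. It is nevertheless very small, since the probability $\beta$ in Proposition~\ref{prop:dilate} decays factorially in $u$.

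The solutions we find all have a large common factor $m$. The argument therefore does not give the expected lower bound $\gg N^{s-k}$ for the number of solutions in a set of positive density, which is known with $(1+o(1))k^2$ variables~\cite{CC}. For the same reason it says nothing about dense subsets of the primes. We do not know how to treat either question in $O(k\log k)$ variables.

\end{document}
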